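\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{df}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\newline\noindent}

\begin{document}
\title{The Levi problem on weakly 1-complete surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a non-compact complex surface with a continuous plurisubharmonic exhaustion function. We show that $X$ is a proper modification of a Stein space, or is proper over an open Riemann surface, or is of Grauert type. In particular $X$ is holomorphically convex as soon as the exhaustion function is strongly plurisubharmonic near one point.
\end{abstract}

\section{Introduction}

Let $X$ be a weakly 1-complete surface, that is, a non-compact connected complex manifold of dimension two with a continuous plurisubharmonic exhaustion function $\phi$. If $\phi$ is strongly plurisubharmonic outside a compact set, then $X$ is holomorphically convex (\cite{G1}, \cite{Na}). In general it is not: in the examples of Grauert (see \cite{G3}) the level sets of $\phi$ are foliated by dense complex curves, and all holomorphic functions are constant. Our question is whether, in dimension two, holomorphic convexity can fail in any other way.

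Ohsawa \cite{Oh} proved, for smooth $\phi$, that one non-constant holomorphic function suffices to make $X$ holomorphically convex. Diederich and Ohsawa \cite{DO} obtained holomorphic convexity for a relatively compact pseudoconvex domain in a surface, provided that its boundary is connected, real analytic and strongly pseudoconvex somewhere. Mongodi, Slodkowski and Tomassini \cite{MST} answered the question completely when $\phi$ is real analytic. For smooth $\phi$ the problem has remained open; see \cite{MT} for an account, and \cite{MS} for domains in the surfaces treated in \cite{MST}. It cannot be reduced to the real analytic case, because an example of Brunella \cite{Br} has a smooth plurisubharmonic exhaustion function but no real analytic one.

Here we solve the problem for every continuous $\phi$, with no K\"ahler assumption. The answer is the following (Theorem \ref{main} and Definition \ref{gt}): \textit{A weakly 1-complete surface is a proper modification of a normal Stein surface, or is proper over an open Riemann surface, or is of Grauert type}. It follows that $X$ is holomorphically convex if $\phi$ is strongly plurisubharmonic near a single point, and that $\phi$ can always be replaced by a smooth function. It also follows that the universal covering of a compact K\"ahler surface is holomorphically convex whenever it is weakly 1-complete. Hence the counterexample to the Shafarevich conjecture announced in \cite{OA} cannot have a weakly 1-complete universal covering.

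Part of the proof resembles the work of Col\c toiu and Joi\c ta \cite{CJ} on coverings of 1-convex surfaces. There a strongly plurisubharmonic function which equals $-\infty$ exactly on a curve (see \cite{CM}, \cite{Co}) controls everything away from the curve. A neighborhood of the curve is treated separately, after the curve has been simplified by a covering. We make the same division, and simplify the curve by a contraction. The difficulty is that the function with poles, which in \cite{CJ} is supplied by 1-convexity, must now be constructed. We obtain it by duality from a Hodge index inequality on the sublevel sets of $\phi$ (Lemma \ref{index}). On compact surfaces, arguments of this kind are due to Buchdahl \cite{Bu} and Lamari \cite{La}. Positive $dd^c$-closed currents appear as obstructions to the Levi problem in Sibony's paper \cite{Sib}. Our use of pluriharmonic functions is close to that in \cite{NR} and \cite{MST}.

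Dimension two is essential. Let $F$ be a unitary flat non-torsion line bundle and $F'$ a negative line bundle on a compact curve. The squared norm is a plurisubharmonic exhaustion function of $F\oplus F'$, strongly plurisubharmonic on a dense open set, yet every holomorphic function is constant on $F$. Note also that we need an exhaustion function: we do not decide whether the theorem of \cite{DO} holds for all smooth boundaries.

\section{Preliminaries}

Surfaces are smooth and connected unless they are called normal. We write $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. A function is strongly plurisubharmonic if locally it is the sum of a plurisubharmonic function and a smooth function with positive definite Levi form.

From now on $X$ is a weakly 1-complete surface, $\phi:X\to\R$ is a continuous plurisubharmonic exhaustion function and $X_c=\{\phi<c\}$. A connected component $\Omega$ of some $X_c$ will be called a \textit{sublevel domain}. Its boundary is not empty, and $\phi=c$ there. The sublevel domains containing a given non-empty compact set form an increasing family which exhausts $X$.

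We fix a Hermitian form $\omega$ on $X$. If a real $(1,1)$-form $e$ has eigenvalues $\lambda_1,\lambda_2$ with respect to $\omega$, we put $|e|^2=(\lambda_1^2+\lambda_2^2)/2$. Since $e\wedge e=\lambda_1\lambda_2\,\omega^2$, we have
\begin{equation}\label{prim}
e\wedge e=-|e|^2\omega^2\qquad\text{whenever }e\wedge\omega=0.
\end{equation}

The operator $Lw=(dd^cw\wedge\omega)/\omega^2$ is elliptic and has no term of order zero. So it satisfies the maximum principle, and on every open set $G\subset\subset X$ with smooth boundary the Dirichlet problem with smooth data has a unique solution in ${\mathcal C}^\infty(\overline G)$; see \cite{GT}. By the Fredholm alternative the formal adjoint equation $L^*\gamma=-1$ also has a smooth solution vanishing on $\partial G$. Integrating by parts we get
\begin{equation}\label{L1}
\int_G|w|\,\omega^2\leq \max|\gamma|\int_G Lw\ \omega^2\qquad\text{if }Lw\geq0\text{ and }w_{|\partial G}=0.
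\end{equation}

We need Richberg's approximation theorem \cite{Ri}, in the form given in \cite{De}.

\begin{teo}\label{rich}
For every $\epsilon>0$ there is a smooth function $\phi_\epsilon$ on $X$ with $\phi\leq\phi_\epsilon\leq\phi+\epsilon$ and $dd^c\phi_\epsilon\geq-\epsilon\omega$.
\end{teo}

If $L\sigma=1$ on $\overline G$, then $L(\phi_\epsilon+\epsilon\sigma)\geq 0$. Letting $\epsilon\to0$, we see that $\phi$ may be used as a subsolution in the maximum principle for $L$.

\begin{df}
A compact connected real hypersurface $\Sigma\subset X$ is called flat if $\Sigma=\{u=0\}$ for a pluriharmonic function $u$ without critical points, defined on a neighborhood $N$ of $\Sigma$.
\end{df}

After shrinking $N$, the function $u$ is a proper submersion with connected fibers onto an interval $(-\epsilon,\epsilon)$. We then call $(N,u)$ a \textit{collar} of $\Sigma$. Each fiber is foliated by complex curves, the leaves of the closed form $d^cu$. This form has the same group of periods $P\subset\R$ on all fibers, and $P\neq0$ because an exact 1-form on a compact manifold has zeros. We say that $\Sigma$ is of \textit{compact type} if $P$ is discrete, and of \textit{dense type} otherwise. In the second case every leaf is dense in its fiber. Indeed, take a vector field $\xi$ on the fiber with $d^cu(\xi)=1$. Its flow permutes the leaves transitively, and preserves each of them at the times belonging to $P$.

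The next definition extends the terminology of \cite{MST}. We put no restriction on the size of the compact set $\{\chi=\alpha\}$.

\begin{df}\label{gt}
$X$ is of Grauert type if there are an interval $I=(\alpha,\beta)$ or $I=[\alpha,\beta)$, with $-\infty\leq\alpha<\beta\leq\infty$, and a continuous proper surjection $\chi:X\to I$ such that:
\nn
a) $\chi$ is plurisubharmonic on $X$ and pluriharmonic on $\{\chi>\alpha\}$,
\nn
b) for each regular value $t\in(\alpha,\beta)$ the set $\{\chi=t\}$ is a flat hypersurface of dense type,
\nn
c) every continuous plurisubharmonic function $X\to\R$ is a convex function of $\chi$.
\end{df}

By c), a holomorphic function on such a surface is constant on a real hypersurface, hence constant.

We collect the facts about complex spaces that will be used. Part a) below is from \cite{G2}, parts b) and c) are from \cite{Na} (see also \cite{FN}), part d) is from \cite{S2}, and part e) is the Stein factorization \cite{Ca}.

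\begin{teo}\label{known}
a) A connected compact curve in a surface can be contracted to a normal point if its intersection matrix is negative definite.
\nn
b) A complex space with a continuous strongly plurisubharmonic exhaustion function is Stein.
\nn
c) A complex space is Stein if it carries a continuous plurisubharmonic function $\psi$ such that all the sets $\{\psi<c\}$ are Stein.
\nn
d) A Stein analytic subset of a complex space has a Stein neighborhood. This applies to analytic subsets of dimension at most one that contain no compact curve.
\nn
e) Let $g$ be a holomorphic map on a complex manifold $Y$, and suppose that the connected components of its fibers are compact. Then these components are the fibers of a proper holomorphic map of $Y$ onto a normal complex space.
\end{teo}

From pluripotential theory we need the following results of Siu \cite{S1}, Kiselman \cite{Ki}, and Bedford and Taylor \cite{BT}, respectively. By $\nu(V,x)$ we denote the Lelong number.

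\begin{teo}\label{ppt}
a) If $V$ is a locally integrable plurisubharmonic function and $c>0$, then $\{x:\nu(V,x)\geq c\}$ is a nowhere dense analytic set. In particular $\nu(V,\cdot)$ takes only countably many values.
\nn
b) If $\Psi(x,\tau)$ is plurisubharmonic on $U\times\{{\rm Re}\,\tau<a\}$, where $U$ is a domain in $\C^n$, and does not depend on ${\rm Im}\,\tau$, then $\inf_\tau\Psi(x,\tau)$ is plurisubharmonic or identically $-\infty$.
\nn
c) For continuous plurisubharmonic functions $v$ on a surface, $(dd^cv)^2$ is a positive measure which depends continuously on $v$ under locally uniform convergence. If two such functions agree outside a compact subset of a relatively compact open set $U$, their measures have the same mass on $U$.
\end{teo}

\section{The Results}

\begin{lem}\label{index}
Let $\Omega$ be a sublevel domain and $T$ a smooth real $(1,1)$-form with compact support in $\Omega$. There is a smooth function $w$ on $\Omega$, tending to $0$ at $\partial\Omega$, such that $dd^cw\wedge\omega=T\wedge\omega$ and
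\begin{equation}\label{hi}
\int_\Omega|T-dd^cw|^2\,\omega^2+\int_\Omega T\wedge T\ \leq\ 2\int_\Omega w\,dd^cT.
\end{equation}
\end{lem}

\begin{proof}
We may suppose that $\Omega$ is a component of $\{\phi<0\}$. Fix a smoothly bounded open set $G$ with $\overline\Omega\subset G\subset\subset X$, and a smooth function $\sigma\geq0$ on $\overline G$ with $L\sigma=1$. In this proof $\epsilon>0$ is small, and $C$ and $M$ are positive constants independent of $\epsilon$.

\textbf{Step 1.} We solve the equation on a smaller open set. Put $r=\phi_\epsilon+\epsilon\sigma+a$, where $a\in(0,\epsilon)$ is chosen so that $0$ is a regular value of $r$. On $G$ we have
$$\phi+a\leq r\leq\phi+C\epsilon,\qquad Lr\geq0,\qquad dd^cr\geq-C\epsilon\omega.$$
The set $D=\Omega\cap\{r<0\}$ is relatively compact in $\Omega$ and has smooth boundary. For small $\epsilon$ it contains any given compact subset of $\Omega$.

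Let $w_\epsilon\in{\mathcal C}^\infty(\overline D)$ be the solution of $Lw_\epsilon=(T\wedge\omega)/\omega^2$ which vanishes on $\partial D$. Comparison with multiples of $\sigma-\max\sigma$ gives $|w_\epsilon|\leq C$. On the support of $T$ we have $r\leq-1/C$, so $|w_\epsilon|\leq-Mr$ there. On the rest of $D$ we have $L(Mr\pm w_\epsilon)\geq0$, and the maximum principle yields
\begin{equation}\label{bar}
|w_\epsilon|\leq-Mr\leq-M\phi\qquad\text{on }D.
\end{equation}
Hence $w_\epsilon=hr$, where $h\in{\mathcal C}^\infty(\overline D)$ and $|h|\leq M$.

\textbf{Step 2.} We show that $\int_D(dd^cw_\epsilon)^2\geq-C\epsilon$. As forms on $\partial D$ we have $d^cw_\epsilon=h\,d^cr$, and therefore $d^cw_\epsilon\wedge dd^cw_\epsilon=h^2d^cr\wedge dd^cr$. The product of $d^cr$ with a semipositive $(1,1)$-form is a positive measure on $\partial D$. So Stokes' formula gives
$$\int_D(dd^cw_\epsilon)^2=\int_{\partial D}h^2\,d^cr\wedge dd^cr\geq-C\epsilon M^2\int_{\partial D}d^cr\wedge\omega.$$
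It remains to bound the last integral. Fix a smooth function $\zeta\geq0$ with compact support in $G$ and equal to $1$ on $\overline\Omega$. Since $r=0$ on $\partial D$ and $dd^cr\wedge\omega\geq0$ on $G$,
$$\int_{\partial D}d^cr\wedge\omega=\int_D(dd^cr\wedge\omega-r\,dd^c\omega)\leq\int_G r\,dd^c(\zeta\omega)-\int_Dr\,dd^c\omega\leq C.$$

\textbf{Step 3.} The form $e=T-dd^cw_\epsilon$ satisfies $e\wedge\omega=0$. By (\ref{prim}) and Step 2,
$$\int_D|e|^2\omega^2+\int_DT\wedge T=2\int_DT\wedge dd^cw_\epsilon-\int_D(dd^cw_\epsilon)^2\leq2\int_Dw_\epsilon\,dd^cT+C\epsilon.$$
By (\ref{bar}) and interior elliptic estimates, along some sequence $\epsilon\to0$ the functions $w_\epsilon$ converge with all derivatives on compact subsets of $\Omega$. The limit $w$ solves the equation and satisfies $|w|\leq-M\phi$. Fatou's lemma gives (\ref{hi}).
\end{proof}

\begin{lem}\label{exact}
Let $\Omega$ be a sublevel domain.
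\nn
a) Let $T$ be a smooth closed real $(1,1)$-form with compact support in $\Omega$ and $\int T\wedge T\geq0$. Then $T=dd^cw$ for a smooth function $w$ on $\Omega$ tending to $0$ at $\partial\Omega$.
\nn
b) Let $A$ be an effective divisor with compact support in $\Omega$ and $A\cdot A\geq0$. Then $\pi[A]=dd^cw$ for a plurisubharmonic function $w$ on $\Omega$ tending to $0$ at $\partial\Omega$.
\end{lem}

\begin{proof}
Part a) is immediate from (\ref{hi}). For b), let $s$ be the canonical section of ${\mathcal O}(A)$, and choose a smooth metric with $|s|=1$ outside a compact subset of $\Omega$. The form $T=\pi[A]-dd^c\log|s|$ is smooth, closed and compactly supported, and $\int T\wedge T=\pi\int_AT=\pi^2A\cdot A$. By a), $T=dd^cw_0$ with $w_0$ tending to $0$ at $\partial\Omega$. We take $w=w_0+\log|s|$.
\end{proof}

\begin{lem}\label{level}
Let $w$ be a non-constant plurisubharmonic function on a sublevel domain $\Omega$. If $w$ tends to $0$ at $\partial\Omega$ and is pluriharmonic outside a non-empty compact set $K$, then $\Omega$ contains a flat hypersurface.
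\end{lem}

\begin{proof}
By the maximum principle $w<0$, so $m=\max_Kw<0$. The set $\{w>m\}$ is open and not empty, and $w$ is a proper pluriharmonic map from it to $(m,0)$. This map is constant on no component, since such a component would be compact. Hence its image is open and contains a regular value $t$. Every component of $\{w=t\}$ is a flat hypersurface.
\end{proof}

\begin{lem}\label{dual}
Suppose that $X$ contains no flat hypersurface. Then every open set $Y\subset\subset X$ carries a locally integrable plurisubharmonic function $V$ with $dd^cV\geq\omega$.
\end{lem}

\begin{proof}
Let ${\mathcal P}$ be the convex cone of smooth semipositive $(1,1)$-forms with compact support in $Y$. For $T\in{\mathcal P}$ put $f_T=dd^cT/\omega^2$.

\textbf{Step 1.} We claim that there is $C>0$ such that
\begin{equation}\label{mass}
\int T\wedge\omega\leq C\sup_X(-f_T)\qquad\text{for all }T\in{\mathcal P}.
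\end{equation}
Otherwise there are $T_j\in{\mathcal P}$ with $\int T_j\wedge\omega=1$ and $dd^cT_j\geq-\omega^2/j$. Choose a component $\Omega$ of some $X_c$ with $\overline Y\subset\Omega$, and let $w_j$ be the function given by Lemma \ref{index} for $T_j$. Fix a smoothly bounded $G\subset\subset X$ containing $\overline\Omega$. By the maximum principle, $w_j\leq0$ and $w_j$ lies above the solution of the same equation on $G$ with zero boundary values. So $\int_\Omega|w_j|\,\omega^2$ is bounded, by (\ref{L1}). As $T_j\wedge T_j\geq0$, (\ref{hi}) gives
$$\int_\Omega|T_j-dd^cw_j|^2\omega^2\leq\frac2j\int_\Omega|w_j|\,\omega^2\longrightarrow0.$$

Take $c'<c$ with $\overline Y\subset X_{c'}$. Outside $\overline Y$ we have $Lw_j=0$, so interior estimates bound the $w_j$ uniformly on the compact set $\Omega\cap\{\phi=c'\}$. The maximum principle then gives $M(\phi-c)\leq w_j\leq0$ on $\Omega\setminus X_{c'}$, with $M$ independent of $j$.

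After passing to a subsequence, $T_j$ converges weakly to a positive current $T$ of mass $1$ supported in $\overline Y$, and $w_j$ converges to a distribution $w$ with $dd^cw=T$. Thus $w$ is a non-constant plurisubharmonic function, pluriharmonic outside $\overline Y$, and it tends to $0$ at $\partial\Omega$. By Lemma \ref{level} this contradicts the hypothesis.

\textbf{Step 2.} For a real test function $f$ on $Y$ put $q(f)=C\sup_X(-f)$ and
$$\tilde q(f)=\inf_{T\in{\mathcal P}}\Big(q(f+f_T)-\int T\wedge\omega\Big).$$
By (\ref{mass}) we have $-q(-f)\leq\tilde q(f)\leq q(f)$, and $\tilde q$ is sublinear. The Hahn--Banach theorem provides a linear form $\ell\leq\tilde q$. Since $|\ell(f)|\leq C\sup|f|$, the formula $\langle V,f\omega^2\rangle=\ell(f)$ defines a distribution $V$. For $T\in{\mathcal P}$ we have $\ell(-f_T)\leq\tilde q(-f_T)\leq-\int T\wedge\omega$, that is, $\langle V,dd^cT\rangle\geq\int T\wedge\omega$. This means that $dd^cV\geq\omega$, and in particular $V$ is a plurisubharmonic function.
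\end{proof}

The next lemma is a simple case of the attenuation of singularities of Kiselman and Demailly. Since \cite{De} deals with compact manifolds, we include a proof.

\begin{lem}\label{reg}
Let $Y'\subset\subset Y$ be open subsets of $X$, and let $V$ be a locally integrable plurisubharmonic function on $Y$ with $dd^cV\geq\omega$. There are a nowhere dense analytic subset $Z$ of $Y$ and a continuous strongly plurisubharmonic function $W:Y'\to[-\infty,\infty)$ such that $\{W=-\infty\}=Z\cap Y'$.
\end{lem}

\begin{proof}
Choose finitely many coordinate balls $B_j''\subset\subset B_j'\subset\subset B_j\subset\subset Y$, with coordinates $z_j$ defined near $\overline B_j$, such that the $B_j''$ cover $\overline{Y'}$. Let $q_j$ be a small positive multiple of $|z_j|^2$, so that $V-q_j$ is plurisubharmonic on $B_j$. For $x$ near $\overline{B_j'}$ and small $t>0$, let $M_j(x,t)$ be the maximum of $V-q_j$ on the closed ball of center $x$ and radius $t$ in the coordinates $z_j$. This function is continuous, it is convex in $\log t$ with slope tending to $\nu(V,x)$ as $t\to0$, and $M_j(x,|e^\tau|)$ is plurisubharmonic in $(x,\tau)$.

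Let $\delta>0$ be small and let $c>0$ be different from all Lelong numbers of $V$. Put $Z=\{\nu(V,\cdot)\geq c\}$ and
$$W_j(x)=q_j(x)+\inf_{0<t\leq\delta}\Big(M_j(x,t)+c\log\frac\delta t\Big).$$
By Theorem \ref{ppt}, $Z$ is analytic and $W_j-q_j$ is plurisubharmonic. On $Z$ we have $W_j=-\infty$. If $x_0\notin Z$, the slope of $M_j(x_0,\cdot)$ with respect to $\log t$ is less than $c$ between two radii $t_1<t_2<\delta$, and the same holds for all $x$ near $x_0$. For these $x$, by convexity, the infimum may be taken over $[t_1,\delta]$. So $W_j$ is finite and continuous outside $Z$. Being upper semicontinuous, it is continuous at the points of $Z$ too.

The changes of coordinates and the functions $q_j$ are Lipschitz. Hence there is $A\geq1$, independent of $c$ and $\delta$, such that on $B_j'\cap B_k'$
$$q_j(x)+M_j(x,t/A)\leq q_k(x)+M_k(x,t)+A\delta\qquad(0<t\leq\delta).$$
Consequently $W_j\leq W_k+c\log A+A\delta$.

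Take smooth functions $\zeta_j$ equal to $0$ on $B_j''$ and to $-1$ near $\partial B_j'$. Fix $\kappa>0$ such that each $q_j+\kappa\zeta_j$ is strongly plurisubharmonic on $B_j'$, and then choose $c$ and $\delta$ with $c\log A+A\delta<\kappa$. Define
$$W(x)=\max\{W_j(x)+\kappa\zeta_j(x):\ x\in B_j'\}.$$
Near a point of $\partial B_j'\cap B_k''$ the $j$-th term does not exceed the $k$-th one. So $W$ is locally the maximum of finitely many continuous strongly plurisubharmonic functions.
\end{proof}

\begin{prop}\label{stein}
If $X$ contains no flat hypersurface, then $X$ is a proper modification of a normal Stein surface.
\end{prop}

\begin{proof}
Let $c\in\R$. Lemmas \ref{dual} and \ref{reg} give an analytic set $Z$ of dimension at most one in a neighborhood of $\{\phi\leq c+1\}$, and a continuous plurisubharmonic function $\rho=e^W$ on $X_{c+1}$ which is strongly plurisubharmonic outside $Z$.

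\textbf{Step 1.} We contract the compact curves. If a compact irreducible curve meets $X_{c+1}$, then $\phi$ is constant on it, so it lies in $X_{c+1}$. Then $\rho$ is constant on it as well, so it is a component of $Z$. Thus there are only finitely many such curves. Since $c$ is arbitrary, the union $E$ of all compact curves of $X$ is a closed analytic set. Each of its connected components lies in a level set of $\phi$ and is therefore compact.

Let $E_1,\dots,E_k$ be the irreducible curves in one of these components. Suppose that their intersection matrix is not negative definite. Then $(\sum a_iE_i)^2\geq0$ for some integers $a_i$, not all zero. As $E_i\cdot E_j\geq0$ for $i\neq j$, the divisor $A=\sum|a_i|E_i$ satisfies $A\cdot A\geq0$. Lemmas \ref{exact} and \ref{level} then produce a flat hypersurface, which is excluded.

So the components of $E$ can be contracted, and we obtain a proper modification $p:X\to X'$ onto a normal surface without compact curves. The functions $\phi$ and $\rho$ descend to continuous functions, denoted by the same letters. They are subharmonic along every holomorphic disk, hence plurisubharmonic by \cite{FN}. We put $X'_c=p(X_c)$.

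\textbf{Step 2.} We show that $X'$ is Stein. The set $Z'=p(Z\cap X_{c+1})$ is analytic in $X'_{c+1}$, contains the singular points of $X'_{c+1}$, and contains no compact curve. By Theorem \ref{known} d), some neighborhood of $Z'$ carries a smooth strongly plurisubharmonic function. Multiplying by a cut-off function, we get a smooth function $\psi$ on $X'_{c+1}$ which is strongly plurisubharmonic on an open neighborhood $U$ of $Z'$.

Near the compact set $\{\phi\leq c\}\setminus U$ the function $\rho$ is strongly plurisubharmonic. Hence, for $M$ large,
$$\psi+M\rho-\log(c-\phi)$$
is a continuous strongly plurisubharmonic exhaustion function of $X'_c$. By Theorem \ref{known} b) every $X'_c$ is Stein, and by part c) so is $X'$.
\end{proof}

For smooth $\phi$ the following proposition is a consequence of a theorem of Nishino \cite{Ni}. Lemma \ref{exact} gives a short proof in general.

\begin{prop}\label{fibr}
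If $X$ contains a flat hypersurface of compact type, then $X$ admits a proper holomorphic map onto an open Riemann surface.
\end{prop}

\begin{proof}
Let $(N,u)$ be a collar of this hypersurface and $u^*$ the multivalued conjugate of $u$. The periods of $u^*$ form a discrete group, so for a suitable $\lambda>0$ the function $f=\exp\lambda(u+iu^*)$ is single-valued. It is a proper holomorphic submersion of $N$ onto an annulus. Let $U$ be a component of the preimage of a small disk; the fibers of $f_{|U}$ are compact and connected. Choose two of them, $F_1$ and $F_2$. Then $F_i\cdot F_i=0$.

Let $\Omega\supset U$ be a sublevel domain, and let $w_i$ be the function given by Lemma \ref{exact} b) for $F_i$. It is negative and its level sets are compact. The closed meromorphic form $\eta_i=\partial w_i$ has a simple pole along $F_i$ and no other pole. On $U$ the $w_i$ are constant along the fibers, so they are functions of $f$. Hence $\eta_1\wedge\eta_2=0$ on $U$, and therefore on $\Omega$. We can write $\eta_1=g\eta_2$ with $g$ meromorphic on $\Omega$. This function is not constant, because it has a pole along $F_1$, and it satisfies $dg\wedge\eta_2=0$.

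Suppose that $g$ has a point of indeterminacy. It lies outside $U$, so $w_2$ is pluriharmonic near it. We resolve the indeterminacy by blow-ups and take an exceptional curve on which $g$ is not constant. Near a general point of this curve $w_2$ is a function of $g$, and it is constant along the curve. So $w_2$ is constant on an open set, which is impossible. Thus $g:\Omega\to{\mathbb P}^1$ is holomorphic.

Near a general point of a component of a fiber, $g$ has the form $z_1^k$ in suitable coordinates, so $dz_1\wedge\partial w_2=0$. It follows that $w_2$ is constant on the connected components of the fibers of $g$, and these components are therefore compact. Theorem \ref{known} e) gives a proper holomorphic map with connected fibers from $\Omega$ onto a Riemann surface $R_\Omega$, which is open because $\Omega$ is not compact.

Let $\Omega'\supset\Omega$ be another sublevel domain. Since $\phi$ is constant on the fibers of $\Omega'\to R_{\Omega'}$, the domain $\Omega$ is a union of such fibers. A holomorphic map from a connected compact curve to an open Riemann surface is constant, so the two maps have the same fibers in $\Omega$. Thus $R_\Omega$ is an open subset of $R_{\Omega'}$ whose preimage is $\Omega$, and $X$ maps properly onto $\bigcup R_\Omega$.
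\end{proof}

\begin{lem}\label{convex}
Let $\chi$ be a proper pluriharmonic map from an open set $U\subset X$ onto an open interval. Suppose that its regular level sets are flat hypersurfaces of dense type. Then every continuous plurisubharmonic function $v$ on $U$ is a convex function of $\chi$, and every pluriharmonic function on $U$ is an affine function of $\chi$.
\end{lem}

\begin{proof}
On a regular level set $v$ attains its maximum. It is constant on the leaf through a maximum point, hence on the whole level set. The map $\chi$ is open and its regular values are dense, so $v=F\circ\chi$ with $F$ continuous. For every affine function $l$, the function $v-l\circ\chi$ satisfies the maximum principle on the compact sets $\chi^{-1}([s,t])$. Thus $F$ is convex. For the last assertion we apply this to $v$ and $-v$.
\end{proof}

\begin{lem}\label{pot}
Let $\Sigma$ be a flat hypersurface of dense type with collar $(N,u)$, and let $\Omega\supset\Sigma$ be a sublevel domain. There is a continuous plurisubharmonic function $w<0$ on $\Omega$ which tends to $0$ at $\partial\Omega$, is pluriharmonic outside $\Sigma$, and equals $|u|+au+b$ near $\Sigma$ for some constants $a$ and $b$. On each component of $\Omega\setminus\Sigma$ either $w>b$, or $w\equiv b$ and the component is relatively compact in $\Omega$.
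\end{lem}

\begin{proof}
We may suppose that $N\subset\Omega$ and $u(N)=(-\epsilon,\epsilon)$. Let $\theta$ be a smooth function with $\theta(t)=|t|$ for $|t|\geq\epsilon/2$. The form $T=dd^c\theta(u)=\theta''(u)\,du\wedge d^cu$, extended by zero, is closed and satisfies $T\wedge T=0$. Write $T=dd^cw_0$ as in Lemma \ref{exact} a). Put $w=w_0+|u|-\theta(u)$ on $N$ and $w=w_0$ elsewhere.

The function $w-|u|$ is pluriharmonic on $N$, hence affine in $u$ by Lemma \ref{convex}. The maximum principle gives $w<0$, and in particular $b<0$. The last assertion follows from the minimum principle on $\Omega\setminus\Sigma$.
\end{proof}

\begin{teo}\label{main}
Let $X$ be a weakly 1-complete surface. Then exactly one of the following holds:
\nn
i) $X$ is a proper modification of a normal Stein surface,
\nn
ii) $X$ admits a proper holomorphic map onto an open Riemann surface,
\nn
iii) $X$ is of Grauert type.
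\end{teo}

\begin{proof}
The three possibilities exclude each other, since the maximal number of holomorphic functions with generically independent differentials is $2$, $1$ and $0$ respectively. By Propositions \ref{stein} and \ref{fibr} we may suppose that $X$ contains flat hypersurfaces and that all of them are of dense type. We prove that $X$ is then of Grauert type. There are two cases.

\textbf{Case 1.} There is a non-constant pluriharmonic function $\chi$ on $X$.

Let $\Sigma$ be any flat hypersurface. By Lemma \ref{convex} it has a collar $(N,u)$ with $u=\chi-t$ for some $t$. Let $\Omega\supset N$ be a sublevel domain, and take $w$, $a$, $b$ as in Lemma \ref{pot}. Let $\Omega_\pm$ be the component of $\Omega\setminus\Sigma$ containing $N\cap\{\pm u>0\}$; there are no other components. By the identity principle $w=(a\pm1)u+b$ on $\Omega_\pm$, and in particular $\Omega_+\neq\Omega_-$.

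Neither component is relatively compact in $\Omega$, for otherwise $u$ would vanish on its boundary and hence on all of it. So $w>b$ on both, which gives $\pm u>0$ on $\Omega_\pm$. Since $w$ is negative and tends to $0$ at $\partial\Omega$, the function $\chi$ maps $\Omega$ properly onto an open interval $I_\Omega$. Moreover $\Omega\cap\{\chi=t\}=\Sigma$. As $\Omega$ is arbitrarily large, every flat hypersurface is a full level set of $\chi$ in $X$.

In particular, if $s\in I_\Omega$ is a regular value of $\chi_{|\Omega}$, then $\{\chi=s\}$ is a flat hypersurface contained in $\Omega$. These values are dense in $I_\Omega$ and $\chi$ is open, so $\chi^{-1}(I_\Omega)\subset\overline\Omega$. By properness $\chi(\partial\Omega)$ does not meet $I_\Omega$, hence $\chi^{-1}(I_\Omega)=\Omega$. Therefore $\chi$ maps $X$ properly onto the open interval $\bigcup I_\Omega$, and its regular level sets are flat hypersurfaces. Lemma \ref{convex} gives condition c) of Definition \ref{gt}.

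\textbf{Case 2.} All pluriharmonic functions on $X$ are constant.

Then the same is true on some sublevel domain $\Omega_0$, and so on all larger ones. Indeed, otherwise Lemma \ref{convex} would show that the function $u$ of a small collar extends pluriharmonically to all large sublevel domains, and hence to $X$.

\textbf{Step 1.} We attach a function $w_\Sigma$ on $X$ to each flat hypersurface $\Sigma$.

Fix a collar of $\Sigma$. The functions given by Lemma \ref{pot} on two sublevel domains containing $\Omega_0\cup\Sigma$ differ, on the smaller one, by a pluriharmonic function, hence by a constant. After adding constants they glue to a continuous plurisubharmonic function $w=w_\Sigma$ on $X$. The support of $dd^cw$ is $\Sigma$, and on $\Sigma$ the function $w$ equals its minimum $b_\Sigma$.

For each large sublevel domain $\Omega$ there is a constant $t_\Omega$ such that $w<t_\Omega$ on $\Omega$ and $w=t_\Omega$ on $\partial\Omega$. The minimum principle on $\Omega'\setminus\overline\Omega$, for larger sublevel domains $\Omega'$, shows that $\Omega=\{w<t_\Omega\}$. So $w$ maps $X$ properly onto an interval $[b_\Sigma,\beta)$. For $b_\Sigma<t<\beta$ the set $\{w<t\}$ is connected, since by the minimum principle each of its components meets $\Sigma$.

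Let $t\in(b_\Sigma,\beta)$ be a regular value with $\Omega_0\subset\{w<t\}$. We claim that $\{w=t\}$ is connected. Suppose that $\Sigma_1$ and $\Sigma_2$ are two different components. The component $U$ of $X\setminus\Sigma_1$ which contains $\{w<t\}$ also contains $\Sigma_2$. The function $w_{\Sigma_1}$ is pluriharmonic on $U\supset\Omega_0$, hence constant there, so $U$ is relatively compact. As $\partial U\subset\Sigma_1$, we get $w\leq t$ on $U$. This is false near $\Sigma_2$, and the claim follows.

For $b_\Sigma\leq t<\beta$, no component of $\{w>t\}$ is relatively compact, by the maximum principle. So each component meets all the level sets of $w$ close to $\beta$, and by the claim $\{w>t\}$ is connected.

\textbf{Step 2.} We construct $\chi$.

By the claim and Lemma \ref{convex}, any two of the functions $w_\Sigma$ are affine functions of each other outside a compact set. The slope is positive, because these functions attain no maximum. After increasing affine changes we may therefore suppose that any two of them agree outside a compact set. Then
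\begin{equation}\label{max}
w_{\Sigma'}=\max(w_\Sigma,b_{\Sigma'})\qquad\text{whenever }b_\Sigma\leq b_{\Sigma'}.
\end{equation}
To see this, let $U$ be either of the connected sets $\{w_\Sigma>b_{\Sigma'}\}$ and $\{w_{\Sigma'}>b_{\Sigma'}\}$. The points of $U$ near which the two functions agree form a non-empty open set. At a limit point of this set in $U$ both functions exceed $b_{\Sigma'}$, so both are pluriharmonic nearby and agree there. Hence they agree on $U$, and (\ref{max}) follows.

Since $\Sigma'$ is the support of $dd^cw_{\Sigma'}$, (\ref{max}) shows that $\Sigma'$ is determined by the number $b_{\Sigma'}$. Now let $\Sigma'$ be a component of a regular level set $\{w_\Sigma=t\}$ with $t>b_\Sigma$. If $b_{\Sigma'}\leq b_\Sigma$, then (\ref{max}) with the roles reversed would give $w_\Sigma=b_\Sigma$ on $\Sigma'$. So $b_{\Sigma'}>b_\Sigma$, and by (\ref{max}) the support of $dd^cw_{\Sigma'}$ lies in $\{w_\Sigma=b_{\Sigma'}\}$. Thus $b_{\Sigma'}=t$. Hence all the regular level sets of $w_\Sigma$ above $b_\Sigma$ are connected.

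Put $\chi=\inf_\Sigma w_\Sigma$ and $\alpha=\inf_\Sigma b_\Sigma\geq-\infty$. By (\ref{max}) we have $\max(\chi,b_\Sigma)=w_\Sigma$ for every $\Sigma$. It follows that $\chi:X\to[\alpha,\beta)$ is a continuous proper surjection which satisfies a) and b) of Definition \ref{gt}. Every $w_\Sigma$ is constant on the compact set $K=\{\chi=\alpha\}$, so the interior of $K$ contains no flat hypersurface.

\textbf{Step 3.} We verify condition c).

Let $v$ be a continuous plurisubharmonic function on $X$. By Lemma \ref{convex}, $v=F\circ\chi$ on $X\setminus K$ with $F$ convex. By the maximum principle $F$ is non-decreasing and $v\leq s$ on $K$, where $s=\lim_{t\to\alpha}F(t)$. We must show that $v=s$ on $K$.

Suppose not, and let $Y$ be a component of $\{v<s\}$. It lies in the interior of $K$, and it is weakly 1-complete, with exhaustion function $-\log(s-v)$. By Proposition \ref{stein}, applied to $Y$, there are holomorphic functions $f_1,f_2$ on $Y$ with $df_1\wedge df_2\not\equiv0$. Put $\psi=|f_1|^2+|f_2|^2$. Choose $\min_Yv<s_1<s_2<s$, and then $M$ such that $M(s_2-s_1)>\psi$ on $Y\cap\{v=s_2\}$. Define
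$$\tilde v=\begin{cases}\max\big(\psi,\,M(v-s_1)\big)&\text{on }Y\cap\{v\leq s_2\},\\ M(v-s_1)&\text{elsewhere.}\end{cases}$$
This function is continuous and plurisubharmonic on $X$, and it equals $\psi$ on $Y\cap\{v<s_1\}$. So $(dd^c\tilde v)^2$ has positive mass on $K$.

Fix $t\in(\alpha,\beta)$. Outside the compact set $\{\chi\leq t\}$, the function $\tilde v$ agrees with $v_0=M\big(F(\max(\chi,t))-s_1\big)$. On every compact set, $v_0$ is a uniform limit of functions $F_k\circ\chi$ with $F_k$ smooth, convex and constant near $\alpha$. The forms $dd^c(F_k\circ\chi)=F_k''(\chi)\,d\chi\wedge d^c\chi$ have square zero. By Theorem \ref{ppt} c) we get $(dd^cv_0)^2=0$, and then $(dd^c\tilde v)^2=0$. This contradiction ends the proof.
\end{proof}

\begin{cor}
Let $X$ be a weakly 1-complete surface. If some continuous plurisubharmonic function on $X$ is strongly plurisubharmonic near one point, then $X$ is a proper modification of a normal Stein surface. In particular $X$ is holomorphically convex, and it is Stein if it contains no compact curve.
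\end{cor}

\begin{proof}
In cases ii) and iii) of Theorem \ref{main}, every non-empty open set contains a non-constant holomorphic disk on which all continuous plurisubharmonic functions on $X$ are constant.
\end{proof}

\begin{cor}
A surface with a continuous plurisubharmonic exhaustion function also has a smooth one.
\end{cor}

\begin{proof}
A holomorphically convex manifold has an exhaustion function of the form $\sum|f_j|^2$ with $f_j$ holomorphic. On a surface of Grauert type we take $F\circ\chi$, where $F$ is smooth and convex, tends to $\infty$ at the open ends of $I$, and is constant near $\alpha$ if $\alpha\in I$.
\end{proof}

For K\"ahler surfaces and linear covering groups, Liu \cite{Li} obtains the conclusion of our last corollary without assuming weak 1-completeness.

\begin{cor}
Let $X$ be an infinite Galois covering of a compact complex surface. If $X$ is weakly 1-complete and does not have exactly two ends, then $X$ is holomorphically convex. In particular, a non-compact universal covering of a compact K\"ahler surface is holomorphically convex if and only if it is weakly 1-complete.
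\end{cor}

\begin{proof}
We have to exclude that $X$ is of Grauert type. If $I$ is open, then $X$ has two ends, because $\chi$ is proper and its regular level sets are connected. If $I=[\alpha,\beta)$, then $\{\chi=\alpha\}$ is the set of points at which all continuous plurisubharmonic functions on $X$ attain their minimum. This non-empty compact set is invariant under the covering group, which is impossible since the group is infinite.

Finally, a group with two ends contains $\Z$ as a subgroup of finite index. It is not the fundamental group of a compact K\"ahler surface, since a finite covering would then have first Betti number $1$.
\end{proof}

\end{document}
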